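\documentclass[11pt]{article}
\usepackage[total={6in, 9in}]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{indentfirst}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{CON}[THM]{Conjecture}
\newtheorem{COR}[THM]{Corollary}
\newcommand{\pf}{\noindent\textbf{Proof}.\quad}
\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\begin{center}Step #1\end{center}}

\begin{document}
\title{Chromatic index of graphs with a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\emph{\textbf{Abstract}.}
Let $G$ be a simple graph with $n$ vertices, maximum degree $\Delta$ and eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$. The overfull conjecture predicts that for $\Delta>n/3$, an overfull subgraph is the only obstruction to an edge $\Delta$-coloring. This criterion was proved for dense, nearly regular quasirandom graphs by Glock, K\"uhn and Osthus and by Shan, and recently for all large graphs with $\Delta\ge n/4$ by Chen, Folz and Shan. We show that it holds whenever $\lambda_4\le(1-\ve)\Delta$ and $\Delta$ is large in terms of $\ve$. The order and the minimum degree are arbitrary, and $\lambda_4$ cannot be replaced by $\lambda_5$. We also show that for all fixed $k$ and $\ve$, the chromatic index can be computed in polynomial time when $\lambda_k\le(1-\ve)\Delta$ and $\Delta$ is large. In particular, it can be computed in polynomial time for all graphs with $\Delta\ge\ve n$.

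\section{Introduction}

Graphs are finite and simple unless they are called multigraphs. Let $G$ be a graph and $S,T\subseteq V(G)$. We write $e(G)=|E(G)|$ and $e_G(S)=e(G[S])$, and $\partial_G(S)$ is the number of edges with exactly one end in $S$. The number of neighbors of $v$ in $T$ is $d_G(v,T)$, and $e_G(S,T)=\sum_{v\in S}d_G(v,T)$. For disjoint $S$ and $T$, the bipartite graph formed by the edges between them is $G[S,T]$. If $H$ is a subgraph, then $G-H$ arises by deleting the edges of $H$. The eigenvalues of the adjacency matrix are $\lambda_1(G)\ge\lambda_2(G)\ge\cdots$, and $[k]=\{1,\ldots,k\}$.

An \emph{edge $k$-coloring} gives the edges colors from $[k]$ so that adjacent edges get different colors. The least $k$ for which one exists is the \emph{chromatic index} $\chi'(G)$. By Vizing's theorem~\cite{Viz}, a graph of maximum degree $\Delta$ has $\chi'(G)=\Delta$ (\emph{class 1}) or $\chi'(G)=\Delta+1$ (\emph{class 2}). Deciding between the two is NP-complete~\cite{Hol}. A subgraph $H$ is \emph{$\Delta$-overfull} if $e(H)>\Delta\lfloor|V(H)|/2\rfloor$, and such a subgraph forces $G$ to be of class 2. We call $G$ \emph{exceptional} if it is of class 2 and has no $\Delta(G)$-overfull subgraph. Chetwynd and Hilton~\cite{CH} made the following conjecture.

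\begin{CON}[Overfull conjecture]
No graph $G$ with $\Delta(G)>|V(G)|/3$ is exceptional.
\end{CON}

For quasirandom graphs the constant $1/3$ is irrelevant. An $n$-vertex graph is \emph{lower-$(p,\ve)$-regular} if $e_G(S,T)\ge(p-\ve)|S||T|$ whenever $S$ and $T$ are disjoint and have size at least $\ve n$. The next result is due to Glock, K\"uhn and Osthus~\cite{GKO} for even $n$ and to Shan~\cite{Shan} for odd $n$.

\begin{THM}\label{quasi}
Given $0<p<1$, there are $\ve,\eta>0$ such that for large $n$, no lower-$(p,\ve)$-regular graph $G$ on $n$ vertices with $\Delta(G)-\delta(G)\le\eta n$ is exceptional. Such graphs can be optimally edge colored in polynomial time.
\end{THM}

Shan~\cite{Shan2} later proved the conjecture for large graphs with $\Delta\ge13n/14$. Chen, McDonald and Shan~\cite{CMS} proved the criterion for dense robust expanders satisfying some degree conditions, and deduced the case $\Delta\ge(1+\ve)n/2$. Finally, Chen, Folz and Shan settled the conjecture for all large graphs.

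\begin{THM}[{\cite[Theorem 1.1]{CFS}}]\label{CFS}
There is an $n_0$ such that no graph with $n\ge n_0$ vertices and maximum degree at least $2\lfloor(n-1)/8\rfloor$ is exceptional.
\end{THM}

All these results require $\Delta$ to be linear in $n$. For sparse graphs, Ferber and Jain~\cite{FJ} proved that a $d$-regular graph of even order is of class 1 if $d$ is large and all nontrivial eigenvalues have absolute value at most $d^{1-\ve}$.

We show that neither density nor near-regularity is needed. Call a nonempty set $S$ \emph{$\ve$-dense} if $2e_G(S)\ge(1-\ve)\Delta(G)|S|$, and let $\nu_\ve(G)$ be the largest number of pairwise disjoint $\ve$-dense sets. If $S_1,\ldots,S_{k+1}$ are disjoint and $\xi$-dense, then at $x=\sum c_j\mathbf 1_{S_j}$ the adjacency form is at least $\sum c_j^2(2e_G(S_j)-\partial_G(S_j))\ge(1-2\xi)\Delta(G)\|x\|^2$. Hence
\begin{equation}\label{spec}
\lambda_{k+1}(G)\le(1-\ve)\Delta(G)\quad\text{implies}\quad\nu_{\ve/3}(G)\le k.
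\end{equation}

\begin{THM}\label{main}
For every $0<\ve<1$ there is a $\Delta_0$ such that the following holds for every graph $G$ with maximum degree $\Delta\ge\Delta_0$. Suppose that $\lambda_4(G)\le(1-\ve)\Delta$, or that $G$ is regular and $\lambda_5(G)\le(1-\ve)\Delta$. Then $\chi'(G)=\Delta$ if and only if $G$ has no $\Delta$-overfull subgraph. More generally, this is true if $\nu_\ve(G)\le3$, or if $G$ is regular and $\nu_\ve(G)\le4$.
\end{THM}

Both indices are best possible. For every $\Delta\ge3$ there are exceptional graphs with at most $4\Delta+9$ vertices, and regular ones with at most $5\Delta+10$ vertices~\cite{CFS}. Since $\sum\lambda_i^2\le n\Delta$, for large $\Delta$ the former have $\lambda_5\le0.9\Delta$ and the latter have $\lambda_6\le0.92\Delta$.

If $G$ is lower-$(p,p/10)$-regular, then $\Delta\ge0.45pn$. A set of size less than $pn/10$ is then too small to be $(p/4)$-dense, and any other set $S$ with $|S|\le n/2$ has $\partial_G(S)\ge0.45pn|S|$. So $\nu_{p/4}(G)\le1$, and the criterion of Theorem~\ref{quasi} holds with no condition on the degrees. We also obtain the following strengthening of the criterion of Ferber and Jain. Its second part confirms a conjecture of Cioab\u a, Guo and Haemers~\cite{CGH} up to finitely many graphs.

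\begin{COR}\label{cor}
If $d$ is large in terms of $\ve$, then every $d$-regular graph of even order with $\lambda_2\le(1-\ve)d$ is of class 1. In particular, all but finitely many connected strongly regular graphs of even order are of class 1.
\end{COR}

We derive Theorem~\ref{main} from Theorem~\ref{CFS} through the following transference theorem.

\begin{THM}\label{transfer}
For all $k\ge1$ and $0<\ve<1$ there is a $\Delta_0$ with the following property. If $G$ is exceptional, $\Delta(G)=\Delta\ge\Delta_0$ and $\nu_\ve(G)\le k$, then some exceptional graph of maximum degree $\Delta$ has at most $(k+\ve)\Delta$ vertices. If $G$ is also regular, then some such graph has at most $(k-1+\ve)\Delta$ vertices.
\end{THM}

For larger $k$ the overfull criterion fails, but the chromatic index is still tractable. The second statement below extends the range $\Delta\ge n/4$ of~\cite{CFS} to every linear range.

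\begin{THM}\label{alg}
For all $k\ge1$ and $0<\ve<1$ there are a $\Delta_0$ and a polynomial time algorithm that computes $\chi'(G)$ for all graphs with $\Delta(G)\ge\Delta_0$ and $\nu_\ve(G)\le k$. In particular, $\chi'(G)$ can be computed in polynomial time for all graphs with $\Delta(G)\ge\ve|V(G)|$.
\end{THM}

The proofs of Corollary~\ref{cor} and of Theorems~\ref{transfer} and~\ref{alg} do not use Theorem~\ref{CFS}. Our results have two limitations. Unlike the algorithm in Theorem~\ref{quasi}, ours returns only the number $\chi'(G)$ and not a coloring. Also, we do not know whether the gap $\ve\Delta$ in Theorem~\ref{main} can be lowered to an absolute constant.

Section 2 collects tools on expanders and edge colorings. Section 3 extends partial edge colorings inside expanders of arbitrary order. Section 4 reduces the coloring of a regular graph to a parity problem on $O(\Delta)$ edges, and Section 5 proves the results above. The division of the work into a parity coloring between clusters and an extension inside them also underlies~\cite{CFS}, where the clusters have linear size and almost full degree.

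\section{Preliminaries}

In a hierarchy such as $0<a\ll b\le1$, the constants are chosen from right to left, each sufficiently small in terms of those already chosen. We write $a=b\pm c$ for $|a-b|\le c$, and $f(S)$ for $\sum_{v\in S}f(v)$. Throughout, $d$ is a large integer that bounds all degrees, and the constants in $O(\cdot)$ depend neither on $d$ nor on the graph. Note that a $d$-regular graph has no $d$-overfull subgraph exactly when $\partial(S)\ge d$ for every odd set $S$. In such a graph, as in any $d$-regular graph, a nonempty set $S$ is $\ve$-dense exactly when $\partial(S)\le\ve d|S|$.

\subsection{Properties of expanders}

A graph with at least two vertices is an \emph{$h$-expander} if $\partial(S)\ge h|S|$ for every set $S$ containing at most half of the vertices. If we delete vertices and edges so that each remaining vertex loses at most $h'<h$ edges, then the rest, if nonempty, is an $(h-h')$-expander. The first lemma is a variant of a theorem of Oveis Gharan and Trevisan~\cite{OT}.

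\begin{LEM}\label{partition}
Let $0<\ve\le1/2$, and let $G$ be $d$-regular with $\nu_\ve(G)\le k$. Then $V(G)$ has a partition $X_1,Y_1,\ldots,X_m,Y_m$ with $m\le k$ such that each $G[X_j,Y_j]$ is a $(2^{-k}\ve d/(9k))$-expander.
\end{LEM}

\pf Put $\ve_j=2^{j-k-1}\ve$, and let $m\in[k+1]$ be largest with $\nu_{\ve_m}(G)\ge m$. Then $1\le m\le k$, and $\xi=\ve_m$ satisfies $\nu_{2\xi}(G)\le m$. Take disjoint $\xi$-dense sets $S_1,\ldots,S_m$, each minimal under inclusion. For nonempty $T\subseteq S_j$, minimality gives
\begin{equation}\label{min}
\partial(T)=2e(T,S_j\setminus T)+\partial(S_j)-\partial(S_j\setminus T)\le2e(T,S_j\setminus T)+\xi d|T|.
\end{equation}
Among the partitions $V_1,\ldots,V_m$ of $V(G)$ with $V_j\supseteq S_j$, choose one with the fewest edges between parts. Clearly $|V_j|\ge2$.

Let $T\subseteq V_j$ and $c=e(T,V_j\setminus T)$. At most one of $T\cap S_j$ and $S_j\setminus T$ is $2\xi$-dense. Replacing $T$ by $V_j\setminus T$ if necessary, assume that $T_1=T\cap S_j$ is not. Then~\eqref{min} gives $2\xi d|T_1|\le\partial(T_1)\le4c$. The set $T_2=T\setminus S_j$ is not $2\xi$-dense either, and moving it to another part does not improve the partition. Hence
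\[2\xi d|T_2|\le\partial(T_2)\le k\,e(T_2,V_j\setminus T_2)\le k(c+\partial(T_1))\le5kc.\]
So $G[V_j]$ is a $(2\xi d/(9k))$-expander. Let $(X_j,Y_j)$ be a maximum cut of $G[V_j]$. It contains at least half of the edges of every cut of $G[V_j]$, since otherwise switching sides on one shore of that cut would enlarge it. \qed

\medskip
A \emph{frame} of $G$ is a partition of $V(G)$ into \emph{cells}, together with a division of the cells into \emph{pairs}. The \emph{type} of an edge is the set of cells containing its ends. The \emph{reduced graph} has the cells as vertices and the types that occur as edges, with loops allowed. We call $G$ \emph{$(\ve,K)$-robust} if $\Delta(G)\le d$ and $G$ has a frame with at most $1/\ve$ cells such that
\begin{enumerate}[(R1)]
\item $G[X,Y]$ is an $\ve d$-expander for every pair $X,Y$;
\item for all cells $P$ and $Q$, possibly equal, $e_G(P,Q)=0$ or $e_G(P,Q)\ge Kd$.
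\end{enumerate}
In this case all degrees and all cell sizes are at least $\ve d$. By (R1), the components of $G$ correspond to those of the reduced graph, and so do their bipartitions.

Since $|V(G)|$ is not bounded in terms of $d$, we need the local lemma.

\begin{LEM}\label{LLL}
Let $d$ be large. Consider finitely many independent random variables and finitely many bad events, each with a positive integer size. Suppose that each bad event of size $s$ is determined by at most $sd^{10}$ variables and has probability at most $\exp(-sd^{1/10})$, and that each variable is involved in at most $d^{10s}$ bad events of size $s$. Then with positive probability no bad event occurs. Conditioning on this changes the probability of an event determined by at most four variables by at most $1/d$.
\end{LEM}

\pf Give a bad event $A$ of size $s$ the weight $x_A=d^{-30s}$. The product of the numbers $1-x_A$ over the bad events that involve any of $w$ given variables is at least $\exp(-4wd^{-20})$. So the general local lemma applies. By~\cite[Theorem 2.1]{HSS}, the conditioning multiplies the probability of an event by at most the inverse of the corresponding product. Apply this to the event and to its complement. \qed

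\medskip
In a graph of maximum degree at most $D$, a vertex lies in at most $D^{2s}$ connected sets of size $s$. The next argument is due to Frieze and Molloy~\cite{FM}.

\begin{LEM}\label{sample}
Let $1/d\ll\beta,\ve\le1$ and $K\ge1$. Every $(\ve,K)$-robust graph $G$ has a spanning subgraph $H$ that is $(\beta\ve/2,\beta K/2)$-robust with the same frame, has $\Delta(H)\le2\beta d$, and contains between a $\beta/2$ and a $2\beta$ fraction of the edges of each type.
\end{LEM}

\pf Keep each edge independently with probability $\beta$. Divide the edges of each type into groups of size between $d/2$ and $2d$. The bad events of size 1 are that a vertex keeps more than $2\beta d$ edges, or that a group keeps a fraction outside $[\beta/2,2\beta]$. For each pair $X,Y$ and each connected set $S$ in $G[X,Y]$ with $|S|\le|X\cup Y|/2$, a bad event of size $|S|$ is that less than a $\beta/2$ fraction of the edges leaving $S$ in $G[X,Y]$ is kept. By Chernoff's bound, Lemma~\ref{LLL} applies. The expansion of an arbitrary set follows by summing over its components. \qed

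\medskip
For random sets of vertices there are too many connected sets to treat them in this way. We describe a poorly expanding set by a small sample of it, an idea familiar from the container method~\cite{KW}. Given a labeling of the vertices, let $P^a$ be the set of vertices of $P$ with label $a$.

\begin{LEM}\label{label}
Let $1/d\ll1/K\ll\ve,\gamma,1/t$, and let $G$ be $(\ve,K)$-robust. There is a random labeling of $V(G)$ with $t$ labels such that {\rm(a)--(c)} always hold, for all cells $P$, pairs $X,Y$, vertices $v$ and labels $a,b$, and such that {\rm(d)} and {\rm(e)} hold.
\begin{enumerate}[(a)]
\item $|P^a|=|P|/t\pm1$.
\item $d_G(v,P^a)=d_G(v,P)/t\pm d^{2/3}$.
\item $G[X^a,Y^b]$ is an $(\ve^2d/(50t^3))$-expander.
\item With probability at least $9/10$, we have $e_G(P^a,Q^b)=(1\pm\gamma)e_G(P,Q)/t^2$ for all cells $P,Q$ and labels $a,b$.
\item Two given vertices receive two given labels with probability at most $2/t^2$.
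\end{enumerate}
\end{LEM}

\pf Divide each cell uniformly at random into blocks of size $t$ and at most one smaller block. Now fix the blocks, and give them independent, uniformly random injective labelings. This ensures (a). For each $v$, the failure of (b) is a bad event of size 1. By Hoeffding's inequality it has probability $O(\exp(-2d^{1/3}))$.

Let $X,Y$ be a pair and $H=G[X,Y]$. For $T\subseteq V(H)$, put
\[\hat T=\{v\in V(H): d_H(v,T)\ge d_H(v)/(2t\sqrt d)\}.\]
We want the following to hold for all $a,b$, where $U=X^a\cup Y^b$:
\begin{equation}\label{finger}
\partial_{H[U]}(\hat T\cap U)\ge\partial_H(\hat T)/(2t^2)-d^{5/4}|T|.
\end{equation}
If $T$ is connected in the cube $H^3$, declare the failure of~\eqref{finger} to be a bad event of size $|T|$. It depends only on the labels within distance 2 of $T$, and it is impossible unless $m=\partial_H(\hat T)\ge d^{5/4}|T|$. The left side of~\eqref{finger} has mean $m/t^2$. Relabeling a block changes it by at most the number $c\le td$ of edges leaving $\hat T$ that meet the block, and $\sum c^2\le2tdm$. By the bounded differences inequality, the bad event has probability at most $t^2\exp(-m/(4t^5d))\le t^2\exp(-d^{1/4}|T|/(4t^5))$. So Lemma~\ref{LLL} applies, and we condition on no bad event occurring. Then~\eqref{finger} holds for every $T$, as both sides are additive over the components of $H^3[T]$.

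To prove (c), put $\ve'=\ve^2/(50t^3)$. Suppose that $S\subseteq U$, $|S|\le|U|/2$ and $\partial_{H[U]}(S)<\ve'd|S|$. Call $v\in U$ \emph{mixed} if it meets at least $d_H(v)/(4t)$ edges between $S$ and $U\setminus S$. At most $8t\ve'|S|/\ve$ vertices are mixed. By (b), an unmixed $v\in S$ has $d_H(v,S)\ge2d_H(v)/(3t)$, while an unmixed $v\in U\setminus S$ has $d_H(v,S)<d_H(v)/(4t)$.

Choose $T\subseteq S$ by taking each vertex independently with probability $d^{-1/2}$. An unmixed vertex lies in the symmetric difference $S\triangle(\hat T\cap U)$ with probability at most $d^{-3}$, and only if it lies in $S$ or has a neighbor in $S$. By Markov's inequality, there is a $T$ with
\[|T|\le3|S|/\sqrt d\quad\text{and}\quad|S\triangle(\hat T\cap U)|\le9t\ve'|S|/\ve\le|S|/2.\]
Both $\hat T$ and $V(H)\setminus\hat T$ then have at least $|S|/2$ vertices, so $\partial_H(\hat T)\ge\ve d|S|/2$. Now~\eqref{finger} gives the contradiction
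\[\frac{\ve d|S|}{4t^2}-3d^{3/4}|S|\le\partial_{H[U]}(\hat T\cap U)\le\frac{10t\ve'd|S|}{\ve}=\frac{\ve d|S|}{5t^2}.\]

Any four vertices lie in different blocks with probability $1-O(1/d)$. By Lemma~\ref{LLL}, their labels are therefore within $O(1/d)$ of being independent and uniform. This gives (e). If $m=e_G(P,Q)\ge Kd$, it also shows that the mean of $(e_G(P^a,Q^b)-m/t^2)^2$ is at most $4dm+O(m^2/d)\le5m^2/K$. So (d) follows from Markov's inequality. \qed

\begin{LEM}\label{factor}
Let $1/d\ll1/K\ll1/A\le\gamma\ll\ve$, and let $B$ be bipartite and $(\ve,K)$-robust. Let $f:V(B)\to[0,d]$ have equal sums on the two sides of each component. Suppose that
\begin{enumerate}[(i)]
\item $f(v)=d_B(v)\pm\gamma d$ for all but at most $A$ vertices $v$;
\item there are numbers $w(P,Q)=w(Q,P)=(1\pm\gamma)e_B(P,Q)$ with $f(P)=\sum_Qw(P,Q)\pm Ad$ for every cell $P$.
\end{enumerate}
Then the edges can be given weights in $[0,4\max f/\delta(B)]$ with total $f(v)$ at each vertex $v$.
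\end{LEM}

\pf Let $Z$ be the set of exceptions in (i). For $z\in Z$, spread $f(z)$ evenly over the edges from $z$ to $V(B)\setminus Z$, and give the edges inside $Z$ weight 0. These weights are at most $2\max f/\delta(B)\le2/\ve$. The remaining demand $f'$ on $B'=B-Z$ still has equal sums on the sides of each component. It satisfies $f'(v)=d_{B'}(v)\pm2\gamma d$ and $f'(P)=\sum_Qw(P,Q)\pm3Ad$.

Changing $w$ by at most $3Ad/\ve$ on each edge of a spanning forest of the reduced graph, we make the last equations exact. By (R2), the new numbers satisfy $w(P,Q)=(1\pm2\gamma)e_{B'}(P,Q)$. Spread $w(P,Q)$ evenly over the edges of $B'$ between $P$ and $Q$. The remaining demand $g$ has $|g|\le4\gamma d$ and sums to zero on every cell.

For each pair $X,Y$, regard $g$ on $X$ and $-g$ on $Y$ as supplies in the $(\ve d/2)$-expander $B'[X\setminus Z,Y\setminus Z]$. The net supply of a set is at most $4\gamma d$ times the smaller of its size and the size of its complement. By the max-flow min-cut theorem, the supplies can be routed with flow at most $8\gamma/\ve$ on each edge. Add to the weight of each edge its signed flow from $X$ to $Y$. All demands are now met, and the weights on $B'$ lie in $[0,2]$. Finally, (i) gives $2\le4\max f/\delta(B)$. \qed

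\medskip
We will combine this with a standard integrality property. In a bipartite graph, a weighting of the edges in $[0,1]$ with integer totals at the vertices is a convex combination of subgraphs with these totals as their degrees.

\subsection{Results on edge colorings}

We use K\"onig's theorem that every bipartite multigraph $B$ has $\chi'(B)=\Delta(B)$, and the following consequence of Haxell's bound on the strong chromatic number.

\begin{THM}[\cite{Hax}]\label{haxell}
Let $H$ have maximum degree at most $D$, where $D\ge1$, and let $V(H)$ be partitioned into sets of size at most $3D$. Then $H$ has a proper vertex coloring with $3D$ colors that is injective on each of these sets.
\end{THM}

\begin{LEM}\label{zero}
There is a nondecreasing function $L(m)$ such that every finite family of vectors in $\{0,\pm1,\pm2\}^m$ with sum zero splits into subfamilies with sum zero and size at most $L(m)$. The same holds if some coordinates are read modulo 2.
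\end{LEM}

\pf The multiplicity vectors of the minimal nonempty families with sum zero form an antichain in $\mathbb N^{5^m}$. By Dickson's lemma this antichain is finite. \qed

\medskip
Let $R$ be a graph whose vertex set is partitioned into \emph{parts} $W_1,\ldots,W_m$. A \emph{parity coloring} of $R$ is an edge $d$-coloring in which each color is missing at an even number of vertices of each part. The next lemma shows that parity is the only obstacle to exact balance. Compare the balancing arguments in~\cite{Shan,CFS}.

\begin{LEM}\label{kempe}
Suppose that $R$ has a parity coloring, and that some of the parts are divided into two sides on which $d-d_R(v)$ has equal sums. Then $R$ has a parity coloring in which each color is missing at equally many vertices on the two sides of each divided part, and is used on at most $e(R)/d+L(m)$ edges.
\end{LEM}

\pf For $v\in W_j$, let $\sigma(v)\in\mathbb Z^m$ be the $j$th unit vector, negated if $v$ lies on the second side of a divided part. Let $f_i$ be the sum of $\sigma(v)$ over the vertices missing color $i$. In a parity coloring all entries of $f_i$ are even. Choose one that minimizes $\sum_i\|f_i\|_2^2$.

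If $W_j$ is divided, then $\sum_if_i(j)=0$. So if some $f_i(j)$ is nonzero, there are colors $i,i'$ for which $g=f_i-f_{i'}$ has $g(j)\ge4$. Interchanging $i$ and $i'$ on a path component of the subgraph with these two colors replaces $(f_i,f_{i'})$ by $(f_i-u,f_{i'}+u)$, where $\|u\|_1\in\{0,2\}$. The vectors $u$ of all these paths sum to $g$. As long as two vectors have opposite signs in some coordinate, replace them by their sum, which again has $\ell_1$-norm 0 or 2. In the end every nonzero entry agrees in sign with $g$.

Regard the nonzero vectors as edges or loops on $[m]$. Each $h\in[m]$ has even degree $|g(h)|$, so $j$ lies on a cycle, possibly of length 1 or 2. The sum $u$ along this cycle has even entries, each between 0 and the corresponding entry of $g$, and $u(j)=2$. Interchanging the colors on the corresponding paths gives a parity coloring and lowers $\sum\|f_i\|_2^2$ by $2\langle u,g-u\rangle>0$. This contradiction proves the balance condition.

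Among the balanced parity colorings, minimize the sum of the squares of the class sizes. Suppose that color $i$ has more than $L(m)$ edges more than color $i'$. The vectors $u$ sum to zero when the coordinates of undivided parts are read modulo 2. By Lemma~\ref{zero}, the paths split into groups of at most $L(m)$ with this property. In some group, color $i$ has between 1 and $L(m)$ more edges than $i'$. Interchanging the colors on that group contradicts minimality. \qed

\medskip
Given $Z\subseteq V(R)$, the \emph{nodes} are the single vertices of $Z$ and the sets $W_j\setminus Z$. A \emph{bundle} is the set of edges of $R$ joining two given nodes. Given also $E_0\subseteq E(R)$ and an integer $L$, a \emph{weak coloring} is a map $E(R)\to[d]$ such that
\begin{enumerate}[(W1)]
\item each color is used on at most $L$ edges, and the number of their ends in $W_j$, counted with multiplicity, has the parity of $|W_j|$ for every $j$;
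\item two edges of the same color do not share a vertex of $Z$, and they are not adjacent if both lie in $E_0$.
\end{enumerate}

\begin{LEM}\label{kernel}
Let $m,L,C$ be fixed. Given $R$, its parts and a set $Z_0$ of at most $C$ vertices, one can find in polynomial time a set $Z\supseteq Z_0$ and a union $E_0$ of bundles, both of size $O(1)$, such that $R$ has a parity coloring whenever it has a weak coloring.
\end{LEM}

\pf For $\tau=\{i,j\}$, let $R_\tau$ consist of the edges between $W_i$ and $W_j$. Choose a set $Y_\tau$ of at most $2L$ vertices that minimizes $r_\tau=e(R_\tau-Y_\tau)$. Let $Z$ consist of $Z_0$, all sets $Y_\tau$, and all vertices of degree more than $r_\tau/(4Lm^2)$ in some $R_\tau-Y_\tau$. Then $|Z|=O(1)$.

The \emph{weight} of an edge of $R_\tau$ is $r_\tau$ if it has no end in $Z$, the size of its bundle minus $2L$ if it has one end in $Z$, and 0 if it has two. The edges of weight at most $4L|Z|$ form a union $E_0$ of bundles, and $|E_0|=O(1)$. For $w\ge0$, a vertex outside $Z$ meets at most $|Z|+w/(4L)$ edges of weight at most $w$.

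A \emph{conflict} is a pair of adjacent edges of the same color, and its \emph{rank} is the larger of their weights. Choose a weak coloring that minimizes the sum of $(3L)^{-\mathrm{rank}}$ over all conflicts. Suppose there is a conflict, and let $e\in E(R_\tau)$ be an edge in it whose weight $w$ equals the rank. Then $w>4L|Z|$. Let $N$ be the color class of $e$.

If $e$ has no end in $Z$, at least $w$ edges of $R_\tau$ avoid $V(N)$. If $e$ has an end $z\in Z$, at least $w$ edges of its bundle meet $V(N)$ only in $z$. Call these edges candidates. At most $2L(|Z|+w/(4L))<w$ edges have the color of an edge of weight at most $w$ that meets $e$ outside $Z$. Choose a candidate $e'$ not among them, and exchange the colors of $e$ and $e'$. Now $e'$ is in no conflict. The edge $e$ is in at most $L$ conflicts, all outside $Z$ and of rank at least $w+1$. So we have a weak coloring with a smaller sum, a contradiction. \qed

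\section{Extending edge colorings in robust graphs}

A \emph{system} $(G,I)$ consists of a graph $G$, a set $I$ of at most $d$ colors, and sets $D_i\subseteq V(G)$ for $i\in I$, such that $d_G(v)=|I|-\ell_I(v)$ for all $v$. Here the \emph{load} $\ell_I(v)$ is the number of $i\in I$ with $v\in D_i$. One should think of $D_i$ as the set of vertices where color $i$ is already present. A \emph{solution} is a decomposition of $G$ into perfect matchings of the graphs $G-D_i$, one for each $i\in I$.

A set $D$ is \emph{admissible} for $G$ if each component has an even number of vertices outside $D$, and each bipartite component has equally many on its two sides. The system is \emph{$(\ve,K,C)$-good} if $G$ is connected and $(\ve,K)$-robust and each $D_i$ is admissible and has size at most $C$. It is \emph{split} if $V(G)$ has a partition into sets $U_a$, $a\in\{\pm1,\ldots,\pm q\}$, such that every edge joins some $U_a$ to $U_{-a}$, $|D_i\cap(U_a\cup U_{-a})|\le1$, and $|D_i\cap U_a|$ does not depend on $i$.

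\begin{LEM}\label{split}
Every split system has a solution.
\end{LEM}

\pf Treat each $G[U_a,U_{-a}]$ separately. If no $D_i$ meets it, it is regular and K\"onig's theorem applies. Otherwise we may assume $D_i\cap U_a=\{v_i\}$ for all $i$. Add a vertex $x$ and an edge $e_i=xv_i$ for each $i$. The result is an $|I|$-regular bipartite multigraph. Color it with $|I|$ colors, and name the colors so that $e_i$ has color $i$. \qed

\begin{LEM}\label{extract}
Let $1/d\ll1/K\ll\ve'\ll\ve,1/C$, and put $q=10C^2$ and $\rho=2^{-5q}$. Let $(G,I)$ be $(\ve,K,C)$-good, and let $J_0\subseteq I$ satisfy $\ve d\le|J_0|\le\delta(G)$. Then there are a set $J\subseteq J_0$ with $|J|\ge\rho|J_0|$, a spanning subgraph $B$, and a frame obtained by dividing each cell into $2q$ cells, with the following properties.
\begin{enumerate}[(i)]
\item $(B,J)$ is a split system.
\item $(G-B,I\setminus J)$ is $(\ve',\ve'K,C)$-good with the new frame.
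\item If $\ell_{J_0}(v)\le\rho|J_0|/2$ for all $v$, then $B$ is $(\ve',\ve'K)$-robust with the new frame and has at most $2q$ components. Moreover, any two sides of these components, equal or not, are joined by an edge of $G-B$, unless $G$ is bipartite and they lie in the same side of $G$.
\end{enumerate}
\end{LEM}

\pf Choose $\ve'\ll\beta\ll\ve_1\ll\ve,1/C$. Apply Lemma~\ref{label} with $\gamma=\beta$ and the labels $\pm1,\ldots,\pm q$. By (e), a given $D_i$ contains two vertices whose labels have the same absolute value with probability at most $C^2/q=1/10$. So we can fix a labeling that satisfies (a)--(d) and for which this happens for at most half of the colors of $J_0$.

The new cells are the sets $P^a$, and the new pairs are $X^a,Y^{-a}$. Let $B^*$ consist of the edges whose ends have opposite labels. If $G$ is not bipartite, a \emph{shore} is a label class. If $G$ is bipartite, a shore is the intersection of a label class with a side of $G$. The reduced graph of $B^*$ consists of $q$ copies of the bipartite double cover of the reduced graph of $G$. So the shores are the sides of the components of $B^*$, and there are at most $4q$ of them. By the pigeonhole principle, there is a set $J\subseteq J_0$ of $r=\lceil\rho|J_0|\rceil$ colors whose sets $D_j$ all meet the same shores and have labels of distinct absolute values.

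Each $D_j$ is admissible for $G$. Hence by (a), changing the labels of at most $A=A(\ve,C)$ vertices makes one, and thus every, $D_j$ with $j\in J$ admissible for $B^*$. We choose these vertices outside $\bigcup_{j\in J}D_j$. This is possible because the union has at most $Cr\le\delta(G)/(4q)$ vertices, while each shore has at least $\delta(G)/(3q)$.

After this change, (a), (b) and (d) hold with errors $A+1$, $2d^{2/3}$ and $2\beta$. Expansion also survives. Sets of size at most $2A$ expand by (b). For a larger set $S$ containing at most half of a pair, both $S$ and its complement in the pair retain at least $|S|/2$ old vertices, and at most $A|S|$ of the edges leaving $S$ are lost. Thus $B^*$ is $(\ve_1,\ve_1K)$-robust.

Apply Lemma~\ref{sample} with parameter $\beta$ to $B^*$ to get $H_0$. If the hypothesis of (iii) holds, apply it again to $B^*-H_0$ to get $H_1$. Otherwise let $H_1$ have no edges. The graph $B^\circ=B^*-H_0-H_1$ is $(\ve_1/2,\ve_1K/2)$-robust, and $\delta(B^\circ)\ge\delta(G)/(4q)$. We seek a subgraph of $B^\circ$ with degrees
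\[f_0(v)=r-\ell_J(v)-d_{H_1}(v).\]
This function is nonnegative and has equal sums on the sides of each component. Put $m=|I|$ and $f=mf_0/(2qr)$, and note that $m/r\le1/(\rho\ve)$.

All but $C/\beta$ vertices have $\ell_I(v)\le\beta d$. For these, both $f(v)$ and $d_{B^\circ}(v)$ equal $m/(2q)\pm\sqrt\beta d/2$. Moreover $m|P|=\sum_Qe_G(P,Q)\pm Cd$ for each old cell $P$. Hence $f(P^a)=\sum_Qw(P^a,Q^{-a})\pm(A+1+2C)d$, where
\[w(P^a,Q^{-a})=\frac{e_G(P,Q)}{4q^2}-\frac{m}{2qr}\,e_{H_1}(P^a,Q^{-a})=(1\pm\sqrt\beta)\,e_{B^\circ}(P^a,Q^{-a}).\]
So Lemma~\ref{factor} applies with $\gamma=\sqrt\beta$. After rescaling, it gives edge weights with totals $f_0$ and values at most $4r/\delta(B^\circ)\le32q\rho\le1$. By integrality the desired subgraph exists. Let $B$ be its union with $H_1$.

Now (i) is clear. The graph $G-B$ contains $H_0$ and $G-B^*$. So it is $(\ve',\ve'K)$-robust, and in its reduced graph $P^a$ and $Q^b$ are adjacent exactly when $P$ and $Q$ are adjacent for $G$. It is therefore connected, and it is bipartite exactly when $G$ is. This gives (ii). Together with $H_1\subseteq B\subseteq B^*$, it also gives (iii). \qed

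\medskip
We can now prove the extension theorem. Covering the leftover edges by a few perfect matchings and finishing with K\"onig's theorem is the approach of~\cite{Vau,FJ,Shan}. Here the bipartite graph used for this purpose may be disconnected, and every color carries a constraint of its own.

\begin{THM}\label{extend}
Let $1/d\ll1/K\ll\ve,1/C$. Let $(G,[d])$ be a system in which $G$ is $(\ve,K)$-robust and each $D_i$ is admissible and has size at most $C$. Suppose that for every edge $uv$, at least $\ve d$ of the sets $D_i$ contain neither $u$ nor $v$. Then the system has a solution.
\end{THM}

\pf Treating the components separately, we may assume that $G$ is connected. Choose
\[1/K\ll\ve_2\ll\theta\ll1/t\ll\ve_1\ll\beta\ll\ve,1/C.\]
To \emph{assign} color $i$ to an edge $uv$ with $u,v\notin D_i$ is to delete the edge and add $u$ and $v$ to $D_i$. A solution of the resulting system gives one of the original system. The proof has five steps.
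\begin{enumerate}[Step 1]
\item Find many colors whose sets $D_i$ put little load on every vertex.
\item Set aside a robust split system $(B,J)$ on some of these colors, and make all other sets $D_i$ admissible for $B$.
\item Complete all but $\theta d$ of the other colors without using $B$.
\item Divide the remaining edges outside $B$ into a few well-spread matchings.
\item Extend these matchings within $B$, and finish with Lemma~\ref{split}.
\end{enumerate}

\step{1}

Start with $Z=\emptyset$ and any set $J_0$ of $\lfloor\ve d/2\rfloor$ colors. While some $z\notin Z$ has $\ell_{J_0}(z)>\beta|J_0|$, add $z$ to $Z$ and keep only the colors $i\in J_0$ with $z\in D_i$. This stops with $|Z|\le C$ and $|J_0|\ge\beta^C\ve d/3$.

For each $z\in Z$ in turn, assign colors to all edges at $z$, and then delete $z$ from the graph and from all sets $D_i$. Throughout, $|D_i|\le2C$. The assignment exists by Hall's theorem: the edges at $z$ and the colors $i$ with $z\notin D_i$ are equal in number, each edge can take at least $\ve d-2C$ of these colors, and each color is excluded for at most $2C$ edges. No color of $J_0$ is assigned. The reduced graph is unchanged, and each set $V(G)\setminus D_i$ loses only the ends of a matching. So the new system, still called $(G,[d])$, is $(\ve/2,K/2,2C)$-good, and $\ell_{J_0}(v)\le\beta|J_0|$ for all $v$.

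\step{2}

Apply Lemma~\ref{extract} with $2C$ and $\beta^C\ve/3$ in place of $C$ and $\ve$, so that $q=40C^2$. We get a split system $(B,J)$ such that $B$ and $G-B$ are $(\ve_1,\ve_1K)$-robust with a common frame $\mathcal P$ of $k\le2q/\ve$ cells, and (iii) holds. With $r=|J|$, we have $r\ge\ve_1d$ and $\ell_J(v)\le\sqrt\beta r$ for all $v$. Call the sides of the components of $B$ shores. Fix $j\in J$. By Lemma~\ref{split}, $D_j$ is admissible for $B$.

For each $i\notin J$, we assign color $i$ to a matching of $G-B$ that has exactly
\[n_U=2C+|D_j\cap U|-|D_i\cap U|\ge0\]
ends in each shore $U$. Afterwards $D_i$ is admissible for $B$ and has size at most $C'=4q(2C+1)$.

To see that this can be done, recall that $D_i$ and $D_j$ are admissible for $G$. So $\sum n_U$ is even, and if $G$ is bipartite, the sums over its two sides are equal. By (iii) and (R2), the required ends can be paired so that the two shores of each pair are joined by at least $\ve_1Kd/2$ edges of $G-B$. Choose the edges greedily, avoiding used edges, the current set $D_i$, and vertices that have already lost $\lfloor\ve_1d/2\rfloor$ edges. This excludes at most $(2C'+3C'/\ve_1)d<\ve_1Kd/2$ edges at any time. What remains of $G-B$ forms an $(\ve_1/2,\ve_1K/2,C')$-good system with the colors outside $J$.

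\step{3}

Put $\alpha=\theta/(10C')$, and take $\lceil\theta d/4\rceil$ colors outside $J$. At most $2C'$ vertices lie in more than half of their sets $D_i$. For each such vertex $v$, add $\lceil\alpha d\rceil$ colors $i\notin J$ with $v\notin D_i$. We obtain a set $I_0$ of at most $\theta d/2$ colors such that every vertex lies outside at least $\alpha d$ of their sets. As long as the colors of $I_0$ remain, the current graph has minimum degree at least $\alpha d$.

While at least $\alpha d$ colors outside $I_0\cup J$ remain, apply Lemma~\ref{extract} to $\lfloor\alpha d\rfloor$ of them, solve the resulting split system, and remove it. The constant $\rho$ of that lemma depends only on $C'$. So the number of rounds is at most $2/(\rho\alpha)$, however much the robustness deteriorates. We end with a system $(F,I')$ with $s=|I'|\le\theta d$, where $F$ is $(\ve_2,\ve_2K)$-robust with a frame refining $\mathcal P$. From now on, cells and types refer to $\mathcal P$. Every type that occurs in $F$ has at least $\ve_2Kd/2$ edges of $F$.

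\step{4}

For $v$ in the $c$th component of $B$, let $\sigma(v)\in\mathbb Z^{2q}$ be plus or minus the $c$th unit vector, according to the side of $v$. By Step 2,
\[\sum_{uv\in E(F)}(\sigma(u)+\sigma(v))=\sum_{i\in I'}\sigma(V(G)\setminus D_i)=0.\]
By Lemma~\ref{zero}, $E(F)$ splits into \emph{pieces} of at most $L=L(2q)$ edges, each with sum zero. Choose them with as few pairs of adjacent edges in a common piece as possible. Then every piece is a matching. Indeed, suppose that $e$ is adjacent to another edge of its piece $\Pi$. At most $4Ld$ edges meet $V(\Pi)$ or lie in a piece that meets $e$. So some edge of the type of $e$ does neither, and exchanging it with $e$ improves the choice.

The \emph{kind} of a piece $\Pi$ is the vector $(|V(\Pi)\cap P|)_{P\in\mathcal P}$. There are at most $\kappa=(2L+1)^k$ kinds, and $L$ and $\kappa$ depend only on $\ve$ and $C$. Each piece meets at most $2Ls$ others. Divide the pieces of each kind into sets of size $6Ls$ and at most one smaller set. Theorem~\ref{haxell} groups the pieces into $6Ls$ matchings, each containing a $1/(6Ls)$ fraction of the pieces of every kind, up to an error of one piece. As $\sum_{v\in P}d_F(v)=s|P|\pm C's$, each of these matchings $M$ satisfies
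\begin{equation}\label{equit}
|V(M)\cap P|=|P|/(6L)\pm(2L\kappa+C')\quad\text{for every cell }P.
\end{equation}

Next apply Lemma~\ref{label} to $B$ with $t$ labels and $\gamma=1/2$, and fix a labeling satisfying (a)--(d). Divide each label class into at most $2C/\sqrt\beta+1$ \emph{zones}, each with total load $\ell_J$ at most $2\sqrt\beta r$. In $B$, every vertex has at most $2d/t$ neighbors in a zone, and a zone meets at most a $4/t$ fraction of the edges of each type. Let $z$ be the number of zones.

Fix one of the matchings $M$. For each kind, list its $n$ pieces in $M$ so that pieces meeting the same set of zones form a consecutive run, and place them in this order at the points $0,1/n,\ldots,(n-1)/n$. Cut $[0,1)$ at the multiples of $1/t$ and at the first point of every run of every kind. This gives at most $t+\kappa2^z$ half-open intervals. The pieces in an interval of length $\lambda$ form a matching $N$. It contains $\lambda n\pm1$ pieces of each kind, all from a single run. Using~\eqref{equit}, we get:
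\begin{enumerate}[(N1)]
\item $\sigma(V(N))=0$, and $V(N)$ lies in the union of at most $2L\kappa$ zones;
\item for some $\mu\in[0,1/t]$, every cell $P$ has $|V(N)\cap P|=\mu|P|\pm(4L\kappa+C')$.
\end{enumerate}
Altogether, $F$ is divided into at most $6Ls(t+\kappa2^z)\le\sqrt\theta d$ such matchings.

\step{5}

By (N1), a set $V(N)$ meets $D_i$ for at most $4L\kappa\sqrt\beta r\le r/2$ colors $i\in J$. So we can give the matchings $N$ distinct colors $i\in J$ with $V(N)\cap D_i=\emptyset$. To each color of $I'$ we attach the empty matching. We process these at most $2\sqrt\theta d$ colors in turn. For a color $i$ with matching $N$, put $U=V(N)\cup D_i$. We will find a perfect matching $M_i$ of $B-U$, edge-disjoint from the earlier ones, such that
\begin{equation}\label{fair}
e_{M_i}(P,Q)\le\frac{8k^2}{\ve_1d}\,e_B(P,Q)\quad\text{for all cells }P,Q.
\end{equation}

Let $B'$ be obtained from $B-U$ by deleting the earlier matchings, and put $\gamma=t^{-1/2}$. Compared with $B$, each vertex of $B'$ has lost at most $2\sqrt\theta d+4L\kappa d/t+C'\le\gamma d/2$ edges. Each type has lost a fraction of at most
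\[16k^2\sqrt\theta/\ve_1+8L\kappa/t+C'/(\ve_1K)\le\gamma/4\]
of its edges. So $B'$ is $(\ve_1/2,\ve_1K/2)$-robust with the same reduced graph as $B$.

We apply Lemma~\ref{factor} to $B'$ and the constant function $r$. The sides of each component have equal size, since $U$ is admissible for $B$. Condition (i) holds because $d_B(v)=r-\ell_J(v)$ and at most $4C/\gamma$ vertices have $\ell_J(v)>\gamma d/2$. Condition (ii) holds with $w=(1-\mu)e_B$, by (N2) and because $r|P|=\sum_Qe_B(P,Q)\pm2Cd$.

Dividing the weights by $r$ gives a fractional perfect matching of $B'$ with weights at most $8/(\ve_1d)$. It is the mean of a random perfect matching $M_i$. Summed over the pairs $(P,Q)$ with $e_B(P,Q)>0$, the ratios $e_{M_i}(P,Q)/e_B(P,Q)$ have mean at most $8k^2/(\ve_1d)$. So some outcome satisfies~\eqref{fair}. Give color $i$ to $N\cup M_i$.

At the end all edges of $F$ are colored, and all colors of $I'$ are complete. The unused edges of $B$ and the unused colors of $J$ form a system. It is split because $(B,J)$ is split, so Lemma~\ref{split} completes the solution. \qed

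\section{Reduction to parity colorings}

Given a partition of $V(G)$ into parts and a set $Z_0$ of vertices, the \emph{skeleton} is the spanning subgraph formed by the edges between different parts and the edges inside $Z_0$. If $G$ is $d$-regular and of class 1, then every skeleton has a parity coloring. Indeed, restrict an edge $d$-coloring of $G$. The vertices of a part that now miss color $i$ are matched to each other by deleted edges of color $i$. For a suitable skeleton, the converse holds.

\begin{THM}\label{reduce}
For all $k\ge1$ and $0<\ve\le1/2$ there are an integer $C$ and an $\alpha>0$ such that the following holds for large $d$. Every $d$-regular graph $G$ with $\nu_\ve(G)\le k$ has a partition $W_1,\ldots,W_m$ with $m\le k$ and a set $Z_0$ of at most $C$ vertices such that
\begin{enumerate}[(i)]
\item at most $Cd$ edges join different parts;
\item each $G[W_j]$ has at least two vertices and is $\alpha d$-edge-connected;
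\item if the skeleton has a parity coloring, then $G$ is of class 1.
\end{enumerate}
\end{THM}

\pf Put $\alpha=2^{-k}\ve/(18k)$. Lemma~\ref{partition} gives a frame with at most $2k$ cells whose pairs are $2\alpha d$-expanders. Choose constants with $1/C_{4k^2+1}\ll\cdots\ll1/C_1\ll1/C_0\ll\alpha$. For some $h$, none of the at most $4k^2$ numbers $e_G(P,Q)$ lies strictly between $C_hd$ and $C_{h+1}d$.

Let $R_0$ consist of the edges of all types with $e_G(P,Q)\le C_hd$, and let $Z_0$ be the set of vertices of degree at least $\alpha d/2$ in $R_0$. Put $R_1=R_0\cup G[Z_0]$, viewed as a spanning subgraph, and $G_1=G-R_1$. Both $e(R_1)/d$ and $|Z_0|$ are bounded in terms of $C_h$ and $\alpha$. The edges between the two cells of a pair are too many to lie in $R_0$. So $G_1$ is $(\alpha,C_{h+1}/2)$-robust. Let $W_1,\ldots,W_m$ be the vertex sets of its components. Then (i) is clear. A cut of $G_1[W_j]$ either divides a pair or contains all edges of some type, which gives (ii).

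Every edge $uv$ of $G$ that is not inside $Z_0$ satisfies
\begin{equation}\label{room}
d_{R_1}(u)+d_{R_1}(v)\le\alpha d/2+(1-\alpha)d=(1-\alpha/2)d.
\end{equation}
So a parity coloring of the skeleton extends greedily to $R_1$. The added edges lie inside parts, so this is again a parity coloring. Apply Lemma~\ref{kempe}, dividing each bipartite component of $G_1$ into its two sides. Its hypothesis holds because $d-d_{R_1}(v)=d_{G_1}(v)$. Let $D_i$ be the set of vertices at which color $i$ is then present. These sets are admissible for $G_1$, and their sizes are bounded in terms of $C_h$, $\alpha$ and $k$. By~\eqref{room}, Theorem~\ref{extend} applies and extends the coloring to $G$. \qed

\medskip
Irregular graphs are handled at the cost of one more dense set.

\begin{LEM}\label{regular}
Let $1/d\ll\ve,1/k$ with $\ve\le1/10$, and let $G$ have $\Delta(G)=d$ and $\nu_\ve(G)\le k$. One can construct in polynomial time a $d$-regular graph $G^*\supseteq G$ such that
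\begin{enumerate}[(i)]
\item $\nu_{\ve/2}(G^*)\le k+1$;
\item if $G$ has no $d$-overfull subgraph, then neither does $G^*$;
\item $G^*$ is of class 1 if and only if $G$ is.
\end{enumerate}
\end{LEM}

\pf Adding an isolated vertex if necessary, we may assume that $n=|V(G)|$ is even. We need a $d$-regular $(d/4)$-expander $H$ of even order at least $4dn$, constructible in time polynomial in $n$. Take a sufficiently large $38$-regular Ramanujan graph from~\cite{LPS}; it has even order and $\lambda_2\le2\sqrt{37}$. Replace each vertex by an independent set of size $b=\lfloor d/38\rfloor$ and each edge by a complete bipartite graph. By the inequality $\partial(S)\ge(\Delta-\lambda_2)|S|/2$, valid in a regular graph for sets $S$ of at most half of the vertices, this gives a $12b$-expander. Add $d-38b$ disjoint perfect matchings of its complement, which exist by Dirac's theorem.

The sum $\sum_v(d-d_G(v))$ is even, say $2h$. Delete a matching of $h$ edges from $H$, and join each of its $2h$ ends to one vertex of $G$, so that all degrees become $d$. Call the result $G^*$, and put $U=V(H)$. Then $G^*[U]$ is a $(d/5)$-expander.

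(i) Among $k+2$ disjoint $(\ve/2)$-dense sets of $G^*$, at least $k+1$ contain at most half of $U$. For such a set $S$, expansion gives $|S\cap U|\le5\ve|S|/2\le|S|/4$. Hence $\partial_{G^*}(S\setminus U)\le\partial_{G^*}(S)+|S\cap U|\le\ve d|S\setminus U|$. So $S\setminus U$ is $\ve$-dense in $G$, and $\nu_\ve(G)>k$, a contradiction.

(ii) Let $S$ be an odd set. Passing to the complement, assume $s=|S\cap U|\le|U|/2$. If $s=0$, then $\partial_{G^*}(S)=d|S|-2e_G(S)\ge d$. If $s\ge5$, then expansion gives $\partial_{G^*}(S)\ge d$. Otherwise $\partial_{G^*}(S)\ge s(d-s)\ge d-1$, and $\partial_{G^*}(S)\equiv d\pmod2$.

(iii) Suppose that $G$ is of class 1, and apply Theorem~\ref{reduce} to $G^*$. A part that contains at most half of $U$ contains at most $5C$ vertices of $U$, by expansion. A part that meets $U$ contains at least $\alpha d$ of them, by Theorem~\ref{reduce}(ii). So $U$ lies in one part, say $W_m$. Extend an edge $d$-coloring of $G$ to the edges between $V(G)$ and $U$, and then greedily to the edges inside $Z_0\cap U$. Every vertex of $G$ sees all colors, so the restriction to the skeleton satisfies the parity condition on each $W_j$ with $j<m$. As $G^*$ has even order, it satisfies it on $W_m$ too. Hence $G^*$ is of class 1. The converse is trivial. \qed

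\section{Proofs of the main results}

Since $\nu_\ve$ is nondecreasing in $\ve$, we may assume $\ve\le1/10$. We write $d=\Delta(G)$.

\medskip
\noindent\textbf{Proof of Theorem~\ref{transfer}}.\quad
By Lemma~\ref{regular}, the first statement follows from the second, applied with $k+1$ and $\ve/2$. So let $G$ be $d$-regular and exceptional. In particular, its order is even. Take $W_1,\ldots,W_m$, $Z_0$ and $C$ from Theorem~\ref{reduce}. The skeleton $R$ has at most $(C+1)d$ edges and has no parity coloring. Apply Lemma~\ref{kernel} with $L=C+1+L(k)$ to get $Z$ and $E_0$. Then $R$ has no weak coloring. The nodes are the vertices of $Z$ and the sets $V_j=W_j\setminus Z$.

We construct a small $d$-regular graph $G'$. Call a pair of distinct nodes \emph{thin} if $G$ has at most $\sqrt d$ edges between them, and \emph{thick} otherwise. Let $T$ be the set of ends outside $Z$ of the edges in thin pairs, so $|T|=O(\sqrt d)$. Put $\eta=\ve/(2k)$. Replace each $V_j$ by $V_j'=(T\cap V_j)\cup Y_j$, where $Y_j$ is a set of new vertices such that $(1+\eta)d\le|Y_j|\le(1+\eta)d+2$ and $|V_j'|\equiv|V_j|\pmod2$.

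Keep $Z$ and all edges in thin pairs. For each thick pair, insert as many edges as $G$ has between these two nodes. Do this so that all their ends outside $Z$ are new vertices, and each new vertex receives at most $C$ edges from the pair. No parallel edges are needed, since a vertex of $Z$ requires at most $d$ edges and two sets $V_i,V_j$ require at most $Cd$.

The vertices of $Z$ now have degree $d$, and all other vertices have degree $O(\sqrt d)$. The missing degrees in $V_j'$ sum to $d|V_j'|-\partial_G(V_j)$, which is even. They lie between $d-O(\sqrt d)$ and $d$, and $|V_j'|\ge(1+\eta)d$. So they satisfy the Erd\H os--Gallai inequalities~\cite{EG}, and we can add a graph on each $V_j'$ to obtain a $d$-regular graph $G'$.

We claim that $G'$ has no $d$-overfull subgraph. Suppose that $S$ is odd and $\partial_{G'}(S)<d$. Each $G'[V_j']$ has at most $1.1d$ vertices and minimum degree at least $0.9d$. So each of its nontrivial cuts has at least $0.9d$ edges, and more than $d$ unless one side is a single vertex. Hence there is a union $S_0$ of nodes of $G'$ such that $S=S_0$ or $S=S_0\triangle\{v\}$ for some $v\notin Z$. The corresponding union $S_1$ of nodes of $G$ satisfies $|S_1|\equiv|S_0|\pmod2$ and $\partial_G(S_1)=\partial_{G'}(S_0)$. As $G$ has no $d$-overfull subgraph, $S\ne S_0$.

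Let $c$ be the number of edges at $v$ with exactly one end in $S_0$. Then $\partial_{G'}(S)=\partial_{G'}(S_0)+d-2c$, so $2c>\partial_{G'}(S_0)$. If $v$ is new, then $c=O(1)$, while $S_0$ separates a thick pair and so $\partial_{G'}(S_0)>\sqrt d$. This is impossible. If $v\in T$, then these $c$ edges also belong to $G$. So the odd set $S_1\triangle\{v\}$ has $\partial_G(S_1\triangle\{v\})<d$, again a contradiction. This proves the claim.

The graph $G''=G'-Y_m$ has at most $(k-1+\ve)d$ vertices. Suppose that it has an edge $d$-coloring. Let $R'$ be the skeleton of $G'$ for $Z_0$ and the parts $W_j'=V_j'\cup(Z\cap W_j)$. Color the edges from $Y_m$ to the other parts so that every vertex of these other parts sees all $d$ colors. In $R'$, give each such edge its own new end in $W_m'$ in place of its end in $Y_m$. Add an isolated vertex to $W_m'$ if necessary to restore the parity of its size. The resulting graph is properly colored. It satisfies the parity condition on $W_j'$ for $j<m$, and hence also on $W_m'$, because its order is even.

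By Lemma~\ref{kempe}, this graph has a parity coloring with at most $L$ edges of each color. Its edges correspond to those of $R$ by a bijection that preserves bundles and is the identity on thin pairs, and so on $E_0$. Transferring the colors gives a weak coloring of $R$, a contradiction. Thus $\chi'(G'')>d$. By Vizing's theorem $\Delta(G'')=d$, and by the claim $G''$ is exceptional. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{main}}.\quad
By~\eqref{spec}, it suffices to prove the statement about $\nu_\ve$. If $G$ were exceptional, Theorem~\ref{transfer} would give an exceptional graph of maximum degree $d$ whose order lies between $d+1$ and $3.1d$. For large $d$ this contradicts Theorem~\ref{CFS}. \qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{cor}}.\quad
Let $S$ be an odd set containing at most half of the vertices. If $|S|\le d$, then $\partial(S)\ge|S|(d-|S|+1)\ge d$. Otherwise $\partial(S)\ge\ve d|S|/2\ge d$. So there is no $d$-overfull subgraph. By~\eqref{spec} and Theorem~\ref{transfer} with $k=1$, if the graph were of class 2, then some graph of maximum degree $d$ would have fewer than $d$ vertices, which is absurd.

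A connected strongly regular graph of order $n$ has $d\ge\sqrt{n-1}$. If it is complete, then $\lambda_2=-1$. Otherwise it contains an induced path on three vertices, so $\lambda_n\le-\sqrt2$. Moreover $-\lambda_2\lambda_n=d-\mu\le d$, where $\mu$ is the number of common neighbors of two nonadjacent vertices. Hence $\lambda_2\le d/\sqrt2$. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{alg}}.\quad
By Lemma~\ref{regular}, after changing $k$ and $\ve$ we may assume that $G$ is $d$-regular. Let $C$ and $\alpha$ be as in Theorem~\ref{reduce}.

We first list polynomially many partitions, including the one given by that theorem. For each $m\le k$ and all distinct vertices $v_1,\ldots,v_m$, add $d$ parallel edges between $v_1$ and each other $v_j$. If the resulting multigraph is $\alpha d$-edge-connected, list all its cuts with at most $(C+k)d$ edges. The cuts whose size is within a fixed factor of the minimum are polynomial in number and can be listed in polynomial time~\cite{NNI}. When $v_j\in W_j$ for all $j$, the multigraph is $\alpha d$-edge-connected, and for $m\ge2$ each $W_j$ is a side of a listed cut. Form all partitions into at most $k$ listed sides, as well as the trivial partition, and keep those with at most $Cd$ edges between parts. Combine each with every set $Z_0$ of at most $C$ vertices. By Theorem~\ref{reduce} and the remark before it, $G$ is of class 1 if and only if all the resulting skeletons have parity colorings.

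To test a skeleton, compute $Z$ and $E_0$ from Lemma~\ref{kernel} with $L=C+1+L(k)$. By Lemmas~\ref{kempe} and~\ref{kernel}, a parity coloring exists if and only if a weak coloring does. The \emph{profile} of a color records which edges of $E_0$ it uses and how many edges it uses in each other bundle. Conditions (W1) and (W2) depend only on the profiles, and only $O(1)$ profiles satisfy them. We try all $d^{O(1)}$ ways of distributing the $d$ colors among these profiles. For each, we check whether every edge of $E_0$ is used once and every other bundle is used exactly up to its size.

Finally, a $(1/2)$-dense set has more than $\Delta(G)/2$ vertices. So $\Delta(G)\ge\ve|V(G)|$ implies $\nu_{1/2}(G)\le2/\ve$, and only finitely many such graphs have $\Delta(G)<\Delta_0$. This gives the second statement. \qed

\end{document}
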